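\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amsthm,amssymb,xspace,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ot}{\widetilde{\mathcal{O}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\maxbox}{\textsc{MaxBox}\xspace}
\newcommand{\anchored}{\textsc{AnchoredBox}\xspace}
\newcommand{\maxhc}{\textsc{MaxHyperclique}\xspace}
\newcommand{\zerohc}{\textsc{ZeroHyperclique}\xspace}
\newcommand{\thin}{\textsc{ThinProduct}\xspace}

\newcommand{\defproblem}[3]{\par\medskip\noindent\fbox{\begin{minipage}{0.96\textwidth}
#1\\ \textbf{Input:} #2\\ \textbf{Task:} #3\end{minipage}}\par\medskip}

\title{On finding a maximum-weight box in $\Oh(n^{d-\eps})$ time}
\author{Claude}
\date{Autonomous unpublished manuscript}

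\begin{document}
\maketitle

\begin{abstract}
In the maximum-weight box problem, we are given $n$ points in $\mathbb{R}^d$ with positive and negative weights, and we look for an axis-parallel box enclosing the largest total weight. The planar case has been solvable in nearly quadratic time since the 1990s, and the general case can be solved in $\Oh(n^d)$ time. The exponent $d$ has been conjectured to be optimal.

We show that it is not. For every fixed $d\ge2$ there are $\eps>0$ and a deterministic algorithm that runs in $\Oh(n^{d-\eps}\polylog(W))$ time on integer weights from $[-W,W]$. In particular, the maximum-weight rectangle and the bichromatic discrepancy of a planar point set can be computed in truly subquadratic time.

First, we reduce the problem to maximizing a sum of $2d$ arrays, each of which ignores one of $2d$ indices. Second, we turn this maximization into counting modulo primes, along the route that Cygan, Mucha, W\k{e}grzycki and W\l{}odarczyk took for $(\min,+)$-convolution. The counting is done with a many-factor version of the thin matrix product of Alman and Vassilevska Williams.
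\end{abstract}

\section{Introduction}

\subsection{Hardness of $(\max,+)$ problems}

Many classic algorithms spend their time taking maxima of sums. Cygan, Mucha, W\k{e}grzycki and W\l{}odarczyk~\cite{CMWW} studied such problems. They reduced knapsack and tree sparsity to a bare $(\max,+)$ operation on arrays, namely convolution. In their appendices, this operation is made algebraic. Comparisons become equations between binary prefixes, and the equations are counted modulo a prime, which works because a nonzero integer has few prime divisors. This step, built on~\cite{VW,CGIMPS}, gave a nondeterministic algorithm, as the prime and its false positives had to be guessed.

Reductions of this kind have recently become a source of ordinary algorithms. Alman and Vassilevska Williams~\cite{AVW} refuted the 3SUM and APSP hypotheses, and thereby sped up every problem known to reduce to them, including $(\min,+)$-convolution and maximum-weight $k$-clique. This says nothing about problems that are only known to be \emph{at least as hard}. They have lost their lower bounds without gaining algorithms.

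\subsection{Hardness of \maxbox}

This paper concerns one such problem from computational geometry.

\defproblem{\maxbox}
{A set of $n$ points in $\mathbb{R}^d$ with integer weights from $[-W,W]$}
{Find the maximum total weight of the points in an axis-parallel box}

Barbay, Chan, Navarro and P\'erez-Lantero~\cite{BCNP} solved it in $\Oh(n^d)$ time and conjectured that the exponent is the best possible. Backurs, Dikkala and Tzamos~\cite{BDT} supported the conjecture with a reduction from maximum-weight $k$-clique. After~\cite{AVW}, that reduction is no longer an obstacle, but we are not aware of any polynomial improvement, even for weights $\pm1$ in the plane.

We obtain one in every dimension $d\ge2$ in two stages, the second of which adapts the algebraic step of~\cite{CMWW}. The first stage rests on a geometric observation. Once a box is required to contain a fixed point, no input point constrains two opposite facets. Hence, if we know roughly where all facets are, then the best exact position of a facet can be tabulated without looking at the opposite one. In the second stage, we count inside small groups of candidates and modulo many primes at once, so nothing has to be guessed.

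\section{Problem definitions and known results}

\subsection{Boxes}

Dobkin, Gunopulos and Maass~\cite{DGM}, motivated by machine learning and computer graphics, gave an $\Oh(n^2\log n)$ algorithm for the planar problem; see also~\cite{Cortes}. The $\Oh(n^d)$ bound of~\cite{BCNP} comes from Chan's algorithm for weighted depth~\cite{Chan}, applied in dimension $2d$, and the techniques of~\cite{Chan} can also save logarithmic factors. If the points fill a planar grid, then we have the maximum subarray problem, which reduces to the $(\min,+)$-product~\cite{TT} and is therefore covered by~\cite{AVW}. For points in general position, that grid would have $n^2$ entries.

We work with the following form of the problem. Let $h=2d$, and call the axes $i$ and $i+d$ \emph{opposite} for $1\le i\le d$. The axis opposite to $i$ is denoted by $\bar\imath$. Vectors are compared coordinatewise.

\defproblem{\anchored}
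{A set of $n$ points $p\in\{0,\dots,n\}^h$ with weights $w(p)$, such that $p_i=0$ or $p_{\bar\imath}=0$ for every $i$}
{Find the maximum of $F(t)=\sum_{p\le t}w(p)$ over $t\in\{0,\dots,n\}^h$}

\subsection{Hypercliques}

An array indexed by tuples $a=(a_1,\dots,a_h)$ \emph{ignores} $a_i$ if its entries do not depend on $a_i$. It is then stored without that index.

\defproblem{\maxhc}
{Integer arrays $f_1,\dots,f_h$ indexed by $a\in[N]^h$, where $f_i$ ignores $a_i$}
{Find the maximum of $f_1[a]+\dots+f_h[a]$}

This is the heaviest $h$-clique in an $(h-1)$-uniform $h$-partite hypergraph, and the naive algorithm takes $\Oh(N^h)$ time. In \zerohc, we ask instead whether the sum equals $0$ for some $a$. For $h=3$ these are the weighted triangle problems solved in~\cite{AVW}. Fischer~\cite{Fischer} has recently announced a refutation of the hyperclique hypothesis. We need a weighted bound for exactly $h=2d$ parts and prove it here in full, without claiming priority for its consequences for hypercliques.

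\subsection{Thin products}

\defproblem{\thin}
{Integer arrays $f_1,\dots,f_h$ indexed by $a\in[N_1]\times\dots\times[N_h]$ and $k\in[D]$, where $f_i$ ignores $a_i$}
{Output $z[a]=\sum_{k\in[D]}f_1[a,k]\cdots f_h[a,k]$ for all $a$}

For $h=2$ this is rectangular matrix multiplication, which Coppersmith~\cite{Cop} performed in nearly the output size when $D$ is a small power of $N_1=N_2$. Starting from an identity of Sch\"onhage~\cite{Sch}, Alman and Vassilevska Williams~\cite{AVW} showed that single entries of such a product can be obtained quickly after a preprocessing that is polynomially cheaper than writing down the product.

\section{Summary of new results}

\begin{theorem}\label{thm:main}
For every $d\ge2$ there exists $\eps>0$ such that \maxbox in $\mathbb{R}^d$ admits a deterministic $\Oh(n^{d-\eps}\polylog(W))$ algorithm.
\end{theorem}

The proof is the following chain of reductions, in which each arrow carries the number of its theorem.
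\[
\maxbox\xrightarrow{\ref{thm:anchor}}\anchored\xrightarrow{\ref{thm:box}}\maxhc
\xrightarrow{\ref{thm:prefix}}\zerohc\xrightarrow{\ref{thm:primes}}\thin
\]
The chain ends with an algorithm.

\begin{theorem}\label{thm:thin}
For all $h\ge1$ and $\delta>0$ there exists $C\ge1$ such that \thin with $N_1,\dots,N_h\ge D^C$ can be solved with $\Oh(N_1\cdots N_h\,D^\delta)$ operations. If the input entries have absolute value at most $X\ge2$, then all computed values are bounded by $(DX)^{\Oh(1)}$.
\end{theorem}

Section~\ref{sec:main} contains the three short reductions. Section~\ref{sec:box} contains the geometric one, which is our main contribution. Theorem~\ref{thm:thin} is proved in Section~\ref{sec:thin}. The proofs do not invoke any result of~\cite{AVW} or~\cite{Fischer}. The resulting $\eps$ is very small, and we have not tried to optimize it.

An optimal box can be recovered with $\Oh(\log n)$ further calls. In each of the $2d$ directions in turn, use binary search to delete the largest halfspace of points whose removal preserves the optimum, and then take the bounding box of what remains. Weights $\pm1$ give the problems that motivated~\cite{DGM}.

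\begin{corollary}
Given $n$ red and blue points in $\mathbb{R}^d$, where $d\ge2$, one can find in $\Oh(n^{d-\eps})$ time, for some $\eps>0$, a box of maximum bichromatic discrepancy and a box that misclassifies the fewest points.
\end{corollary}

\section{Preliminaries}

We write $[N]=\{1,\dots,N\}$ and take logarithms to base $2$. The numbers $d$ and $h$ are constants. The model is the word RAM, and input coordinates are only compared. As in~\cite{CMWW}, running times from now on hide $\polylog(W)$ factors, and $\Ot$ also hides $\polylog(n)$ factors.

A point $p$ \emph{splits} an integer interval $[\alpha,\beta]$ on axis $i$ if $\alpha<p_i\le\beta$. If it does not, then the condition $p_i\le t_i$ has the same truth value for all $t_i$ in the interval. A point with $p_i=0$ splits nothing on axis $i$. To \emph{cut at $p$} means to cut between $p_i-1$ and $p_i$.

\begin{lemma}\label{lem:cut}
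Given $s$ points and an integer $r\ge1$, we can cut an interval at some of these points into at most $r$ parts, each split by at most $s/r$ of them.
\end{lemma}
\begin{proof}
Go from left to right and make every part as long as possible. Each part except the last accounts for more than $s/r$ points, namely those that split it and those at the cut that ends it. No point is counted twice, so there are fewer than $r$ cuts.
\end{proof}

\section{Main reductions}\label{sec:main}

The first reduction is the usual divide and conquer.

\begin{theorem}[\maxbox $\to$ \anchored]\label{thm:anchor}
For $\alpha>1$, an $\Oh(n^\alpha)$ algorithm for \anchored gives an $\Oh(n^\alpha)$ algorithm for \maxbox.
\end{theorem}
\begin{proof}
Let $T_j(n)$ be the time needed to maximize over the boxes whose first $j$ sides contain given numbers $c_1,\dots,c_j$. For $j<d$, let $c_{j+1}$ be the median coordinate on axis $j+1$. Either side $j+1$ of the box contains $c_{j+1}$, or the box lies in one of two open halfspaces with at most $n/2$ points each. Conversely, a box found for the points of one halfspace can be clipped to it. Thus $T_j(n)\le2T_j(n/2)+T_{j+1}(n)+\Oh(n)$, and it suffices to show $T_d(n)=\Oh(n^\alpha)$.

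A box containing $c$ has the form $\prod_{i\le d}[c_i-t_{i+d},\,c_i+t_i]$ with $t\ge0$. Map an input point $x$ to $p$, where $p_i=\max(x_i-c_i,0)$ and $p_{i+d}=\max(c_i-x_i,0)$. Then $x$ is in the box if and only if $p\le t$. Replacing the positive coordinates on each axis with their ranks, which needs only comparisons, gives an instance of \anchored.
\end{proof}

The next two reductions follow Appendices A and B of~\cite{CMWW}. Binary prefixes go back to~\cite{VW}, and the count of prime divisors to~\cite{CGIMPS}.

\begin{theorem}[\maxhc $\to$ \zerohc]\label{thm:prefix}
\maxhc reduces to $\Oh(\log W)$ instances of \zerohc with the same $N$ and with entries of magnitude $\Oh(W)$.
\end{theorem}
\begin{proof}
Add $W$ to all entries to make them nonnegative, and let $M_j=\max_a\sum_i\lfloor f_i[a]/2^j\rfloor$. We want $M_0$, and $M_j=0$ when $2^j>2W$. Appending a bit to each of the $h$ prefixes shows that $2M_{j+1}\le M_j\le2M_{j+1}+h$. Given $M_{j+1}$, we test which of these $h+1$ values are attained and take the largest. After the tested value is subtracted from the first array, each test is an instance of \zerohc.
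\end{proof}

\begin{theorem}[\zerohc $\to$ \thin]\label{thm:primes}
Theorem~\ref{thm:thin} implies that, for every $h\ge2$, \zerohc admits an $\Oh(N^{h-\gamma})$ algorithm for some $\gamma>0$.
\end{theorem}
\begin{proof}
Write $f=f_1+\dots+f_h$, and let $U=\Oh(W)$, $U\ge2$, be a bound on $|f[a]|$. Partition $[N]^h$ into cubes of side $L$ and volume $V=L^h$. We may assume that $L$ divides $N$, as index values can be duplicated. Let $\mathcal{P}$ consist of the first $V\lceil\log U\rceil+1$ primes. For a cube $Q$, define
\[
z[Q]=\bigl|\{(a,\pi)\in Q\times\mathcal{P} : \pi\text{ divides }f[a]\}\bigr|.
\]
If $f[a]=0$ for some $a\in Q$, then $z[Q]\ge|\mathcal{P}|$. Otherwise each $f[a]$ has at most $\log U$ prime divisors, and $z[Q]\le V\log U<|\mathcal{P}|$. So the numbers $z[Q]$ decide the instance.

Let $k=(o,\pi,r_1,\dots,r_h)$ range over the positions $o$ within a cube, the primes $\pi\in\mathcal{P}$, and the tuples of residues whose sum is $0$ modulo $\pi$. Set $g_i[Q,k]=1$ if the entry of $f_i$ at position $o$ of $Q$ is congruent to $r_i$ modulo $\pi$, and $g_i[Q,k]=0$ otherwise. Then $z[Q]=\sum_k\prod_ig_i[Q,k]$, and $g_i$ ignores the $i$-th coordinate of $Q\in[N/L]^h$.

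The primes are at most $V\polylog(VU)$, so $k$ takes $V^{h+1}\polylog(VU)\le V^{h+2}\polylog(U)$ values. Divide these values into $\polylog(U)$ groups of size at most $D=V^{h+2}$. Take $C$ from Theorem~\ref{thm:thin} for $\delta=1/(2h+4)$, and set $L=\lfloor N^{1/(1+Ch(h+2))}\rfloor$, so that $N/L\ge D^C$. For each group, building the arrays takes $\Oh((N/L)^{h-1}D)$ time, and the product takes $\Oh((N/L)^hD^\delta)=\Oh(N^h/\sqrt V)$ time. Since $V=N^{\Omega(1)}$, the claim follows.
\end{proof}

\section{The reduction from \anchored to \maxhc}\label{sec:box}

\begin{theorem}[\anchored $\to$ \maxhc]\label{thm:box}
Let $h=2d\ge4$ and $0<\gamma\le1$. If \maxhc with $h$ arrays can be solved in $\Oh(N^{h-\gamma})$ time, then \anchored can be solved in $\Oh(n^{d-\gamma/(9h^3)})$ time.
\end{theorem}

\subsection{The grid}

Assume that $n$ is large, and fix
\[
\tau=\bigl\lceil n^{\gamma/(8h^3)}\bigr\rceil,\qquad g=\bigl\lceil\sqrt{n/\tau}\,\bigr\rceil,\qquad \Theta=\tau^{3h+1}.
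\]
Using Lemma~\ref{lem:cut}, cut each axis into at most $g$ \emph{strips}, each split by at most $n/g\le\sqrt{n\tau}$ points. A \emph{cell} is a product of strips $a=a_1\times\dots\times a_h$, and we identify it with the tuple $(a_1,\dots,a_h)$.

For $i\ne j$, let $P_{ij}(a)$ be the set of points that split both $a_i$ and $a_j$. It depends only on these two strips, and $P_{i\bar\imath}(a)$ is always empty. The pair $(a_i,a_j)$ is \emph{heavy} if $|P_{ij}(a)|>\Theta$. A cell without a heavy pair is \emph{light}. A point belongs to at most one such set for each pair of axes, so all the sets can be listed in $\Ot(n)$ time.

There are nearly $n^d$ cells, so we cannot afford to examine them one by one. Light cells are handed to \maxhc. Heavy pairs are treated directly, because many points crowded into one pair of strips can be summarized by a small table.

\subsection{Light cells}

The \emph{signature} of a vector $t$ in a light cell $a$ is the tuple $\kappa$ of numbers
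\begin{equation}\label{eq:sig}
\kappa_{ij}=\bigl|\{q\in P_{ij}(a): q_i\le t_i\}\bigr|\qquad(i\ne j).
\end{equation}
There are at most $K=(\Theta+1)^{h(h-1)}$ signatures, and $K\Theta\le\tau^{3h^3}$.

\begin{lemma}\label{lem:light}
In total time $\Oh(n^d/\tau+K\Theta g^{h-1})$ we can construct, for every signature $\kappa$, arrays $f^\kappa_1,\dots,f^\kappa_h$ with entries in $\Z\cup\{-\infty\}$ such that $f^\kappa_i$ ignores $a_i$ and the following holds. If $a$ is light, then $\sum_if^\kappa_i[a]$ is the maximum of $F(t)$ over the vectors $t\in a$ with signature $\kappa$. If there is no such vector, or if $a$ is not light, then the sum is $-\infty$.
\end{lemma}
\begin{proof}
Let $t\in a$. We classify the points by the strips of $a$ that they split.

\emph{Exactly one strip.} Let $\phi_i(a,t_i)$ be the total weight of the points $p\le t$ that split $a_i$ and no other strip of $a$. It depends on $t$ only through $t_i$. Moreover, it does not depend on $a_{\bar\imath}$, because a point that splits $a_i$ has $p_i>0$ and hence $p_{\bar\imath}=0$. Define
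\[
e^\kappa_i[a]=\max\{\phi_i(a,t_i): t_i\in a_i\text{ satisfies \eqref{eq:sig} for all }j\ne i\}.
\]
We set $e_i^\kappa[a]=-\infty$ if there is no such $t_i$ or if some pair $(a_i,a_j)$ is heavy. Since $P_{i\bar\imath}(a)$ is empty, $e_i^\kappa$ ignores $a_{\bar\imath}$.

\emph{No strip, or at least two.} If such a point $p$ does not split $a_i$, then $p_i\le t_i$ is equivalent to $p_i\le\min a_i$. If it splits $a_i$, then it also splits some other strip $a_j$. Take the smallest such $j$. As $p\in P_{ij}(a)$, we have
\[
p_i\le t_i\iff\bigl|\{q\in P_{ij}(a):q_i\le p_i\}\bigr|\le\kappa_{ij}.
\]
Thus $p\le t$ is equivalent to a test involving only $a$ and $\kappa$, and this test does not involve the strips on axes where $p$ is zero. Let $\chi^\kappa[a]$ be the total weight of the points of this class that pass the test and have $p_1=0$. Let $\bar\chi^\kappa[a]$ be the same for the points with $p_1>0$, which have $p_{\bar1}=0$. Then $\chi^\kappa$ ignores $a_1$, and $\bar\chi^\kappa$ ignores $a_{\bar1}$. If two strips that one of these arrays does not ignore form a heavy pair, we put $-\infty$ in that entry instead.

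For $t$ with signature $\kappa$ in a light cell, we have obtained
\[
F(t)=\chi^\kappa[a]+\bar\chi^\kappa[a]+\sum_i\phi_i(a,t_i).
\]
Having signature $\kappa$ is a separate condition on each coordinate $t_i$, so the coordinates can be optimized independently. It remains to put $f^\kappa_{\bar\imath}=e^\kappa_i$ for all $i$, and then to add $\chi^\kappa$ to $f^\kappa_1$ and $\bar\chi^\kappa$ to $f_{\bar1}^\kappa$.

We now bound the time. Fix $i$ and all strips except $a_{\bar\imath}$. Scan the at most $n/g$ points that split $a_i$ in the order of $p_i$, processing equal coordinates together, and maintain $\phi_i$ and the counters~\eqref{eq:sig}. This gives $e^\kappa_i[a]$ for all $\kappa$ in $\Oh(n/g+K)$ time. The scans cost $\Oh(ng^{h-2})=\Oh(n^d/\tau^{d-1})$ in total, plus $\Oh(Kg^{h-1})$.

In $\chi^\kappa$ and $\bar\chi^\kappa$, the points that split no strip contribute $(h-1)$-dimensional prefix sums, which are computed once in $\Ot(n)+\Oh(g^{h-1})$ time. The other points come from $\Oh(1)$ lists of length at most $\Theta$, in which we precompute the ranks used by the test. They cost $\Oh(\Theta)$ per entry.
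\end{proof}

\subsection{Heavy pairs}

The next proof uses the subdivision of Overmars and Yap~\cite{OY} and Chan's simplification of one-dimensional terms~\cite{Chan}, on all axes except the two heavy ones.

\begin{lemma}\label{lem:heavy}
Let $(a_i,a_j)$ be a heavy pair split by $s>\Theta$ common points. The maximum of $F(t)$ subject to $t_i\in a_i$ and $t_j\in a_j$ can be computed in $s\,n^{d-1+o(1)}/\tau$ time.
\end{lemma}
\begin{proof}
Opposite axes play no role here, so renumber the axes to have $(i,j)=(1,2)$. Let $P$ be the set of the $s$ points. A \emph{region} $\Delta$ is a product of intervals whose first two sides are $a_1$ and $a_2$. We call its sides $3,\dots,h$ \emph{free} and define two sets:
\begin{itemize}
\item $A(\Delta)$ consists of the points that split at least two free sides;
\item $B(\Delta)$ consists of the points that split a free side and at least one of $a_1,a_2$.
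\end{itemize}
Both sets can only shrink in a subregion. The initial region, whose free sides are entire axes, has $|A|\le n$ and $|B|\le2\sqrt{n\tau}$.

\emph{Summaries.} A point outside $E=A(\Delta)\cup B(\Delta)\cup P$ splits at most one side. Hence, on $\Delta$,
\[
F(t)=c+\sum_{i=1}^h\phi_i(t_i)+\sum_{p\in E,\ p\le t}w(p)
\]
for a constant $c$ and functions $\phi_i$ of one variable. Cutting at the points of $E$ divides each side into at most $|E|+1$ \emph{segments}. The \emph{summary} of $\Delta$ consists of $c$, the set $E$, and the maximum of each $\phi_i$ on each segment.

The initial summary takes $\Ot(n)$ time. Given the summary of $\Delta$, we can compute in $\Ot(|E|)$ time the summary of any subregion whose sides are unions of segments. Indeed, a point that leaves $E$ contributes either a constant or a step function of one variable that is constant on each old segment. We add these contributions and then merge segments by taking maxima.

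\emph{One round.} Let $\rho=\lceil\log n\rceil$. To subdivide $\Delta$, for $i=3,\dots,h$ in turn we cut side $i$ of every current piece. We apply Lemma~\ref{lem:cut} with $r=\rho$ to three sets and use all the resulting cuts. The sets are $A(\Delta)$, $B(\Delta)$, and the set of points of $A(\Delta)$ that split one of the sides $3,\dots,i-1$ of the piece. By the earlier cuts, the third set has at most $h|A(\Delta)|/\rho$ elements.

This produces at most $(3\rho)^{h-2}$ subregions $\Delta'$, whose sides are unions of segments. A point of $A(\Delta')$ splits two sides $i'<i$, so it was in the third set when side $i$ was cut. Consequently,
\[
|A(\Delta')|\le h^2|A(\Delta)|/\rho^2,\qquad |B(\Delta')|\le h|B(\Delta)|/\rho.
\]

\emph{All rounds.} After $m$ rounds, put $r=\rho^m$. We stop as soon as $r\ge\sqrt{n/\tau^3}$. Then $m=\Oh(\log n/\log\log n)$, so the constant factors lost in the rounds multiply to $n^{o(1)}$. Up to such factors, after $m$ rounds there are at most $r^{h-2}$ regions, each with $|A|\le n/r^2$ and $|B|\le\sqrt{n\tau}/r$. Processing them costs
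\[
n^{o(1)}\cdot r^{h-2}\bigl(n/r^2+\sqrt{n\tau}/r+s\bigr),
\]
which is nondecreasing in $r$ because $h\ge4$. In the end we have $(n/\tau^3)^{d-1}n^{o(1)}$ regions, with $|A|\le\tau^3n^{o(1)}$ and $|B|\le\tau^2n^{o(1)}$. As $s>\tau^3$, all rounds together cost $s\,n^{o(1)}$ per final region.

\emph{Final regions.} Cutting at the points of $B$ divides each of $a_1,a_2$ into at most $|B|+1$ \emph{classes}, which are unions of segments. Write $F=F'+F''$, where $F'$ collects $\phi_1$, $\phi_2$ and the terms of the points in $P\setminus B$. These points split no free side, so $F'$ depends only on $t_1$ and $t_2$. Points of $A\setminus B$ split neither $a_1$ nor $a_2$, so $F''$ depends on $t_1,t_2$ only through their classes.

We first tabulate the maximum of $F'$ on each pair of classes. Sweep over the segments of $a_1$, keeping a segment tree over the segments of $a_2$. A point of $P\setminus B$ causes at most one addition to a suffix, and at each step of the sweep we make one range maximum query per class of $a_2$. This takes $\Ot(|E|(|B|+1))=s\tau^2n^{o(1)}$ time.

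Then we try all pairs of classes together with all choices of one segment on each free side. Only points of $A\cup B$ split free sides, so this takes $\Oh((|A|+|B|+1)^{h+1})=\tau^{3h+3}n^{o(1)}$ time. This is at most $s\tau^2n^{o(1)}$, since $s>\Theta$.

The total time is $(n/\tau^3)^{d-1}\,s\tau^2\,n^{o(1)}\le s\,n^{d-1+o(1)}/\tau$, where we use $d\ge2$.
\end{proof}

\subsection{Combining the two cases}

\begin{proof}[Proof of Theorem~\ref{thm:box}]
Apply Lemma~\ref{lem:heavy} to every heavy pair. The values of $s$ sum to at most $h^2n$, so this costs $n^{d+o(1)}/\tau$.

For light cells, solve the $K$ instances from Lemma~\ref{lem:light}, padded with $-\infty$ to have $N=g$. Finite entries have absolute value at most $2nW$. We may therefore replace $-\infty$ with $-5hnW$, which makes every affected sum smaller than every value of $F$. Since $g\le\sqrt n$ and $\gamma\le1$, this part costs
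\[
\Ot\bigl(n^d/\tau+\tau^{3h^3}g^{h-\gamma}\bigr)=\Ot\bigl(n^d/\tau+n^{d-\gamma/8}\bigr).
\]
Every $t$ lies in a light cell or in a cell with a heavy pair, so the largest value found is the answer. The total time is $n^{d-\gamma/(8h^3)+o(1)}$.
\end{proof}

\section{Computing thin products}\label{sec:thin}

\subsection{Two factors}

The two lemmas below are a variant of the construction of Alman and Vassilevska Williams~\cite{AVW}, and the zero-sum cancellation is Sch\"onhage's~\cite{Sch}. We need the construction as an explicit identity, with an arbitrarily large amount of sharing.

Let $u$ and $v$ be matrices of variables, with rows $u_I$ and $v_J$. By a \emph{product} we mean an expression $\varphi(u)\psi(v)$, where $\varphi$ and $\psi$ are linear forms with integer coefficients. Products with different labels are regarded as different, even if they happen to be equal.

\begin{lemma}\label{lem:base}
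Let $\ell\ge1$ and $R=\ell\,3^{\ell-1}$, and let $u,v$ be $R\times4$ matrices. Every $\langle u_I,v_J\rangle$ can be written as a sum of one \emph{private} product and nine \emph{shared} products, in such a way that each shared product is used by exactly $\ell$ pairs $(I,J)$.
\end{lemma}
\begin{proof}
View each row as a $2\times2$ matrix and extend it to a $3\times3$ matrix. For a row of $u$, the new column is zero and the new row makes all column sums zero. For a row of $v$, the new row is zero and the new column makes all row sums zero. Inner products between the rows of $u$ and $v$ do not change.

Index the rows by $\Z_\ell\times[3]^{\ell-1}$. For $\alpha\in[3]^{\Z_\ell}$, let $\alpha_{-j}\in[3]^{\ell-1}$ be $\alpha$ with coordinate $j$ deleted. For $c\in\Z_\ell$ and $\alpha,\beta\in[3]^{\Z_\ell}$, the shared product labeled $(c,\alpha,\beta)$ is $\tilde u\tilde v$, where
\[
\tilde u=\sum_{j\in\Z_\ell}u_{(j,\alpha_{-j})}[\alpha_j,\beta_j],\qquad
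\tilde v=\sum_{j\in\Z_\ell}v_{(j+c,\beta_{-j})}[\alpha_j,\beta_j].
\]
A pair of rows can be written uniquely as $I=(j,\alpha_{-j})$, $J=(j+c,\beta_{-j})$. It uses the nine shared products obtained by choosing $(\alpha_j,\beta_j)=(x,y)\in[3]^2$. Thus each shared product is used by one pair for every $j$.

Fix $I$ and $J$, and let $x,y$ vary. The summands of $\tilde u$ with index different from $j$ do not depend on $y$, and those of $\tilde v$ do not depend on $x$. So $\tilde u=u_I[x,y]+\xi_x(u)$ and $\tilde v=v_J[x,y]+\zeta_y(v)$ for some linear forms $\xi_x,\zeta_y$. Since $\sum_xu_I[x,y]=0$ and $\sum_yv_J[x,y]=0$, the mixed terms cancel, and
\[
\sum_{x,y}\tilde u\tilde v=\langle u_I,v_J\rangle+\Bigl(\sum_x\xi_x(u)\Bigr)\Bigl(\sum_y\zeta_y(v)\Bigr).
\]
The negative of the last term is the private product of $(I,J)$.
\end{proof}

\begin{lemma}\label{lem:power}
Fix $\delta>0$ and $E\ge1$. For every $D=4^m$ with $m\ge1$, in $D^{\Oh(1)}$ time we can construct a number $S=D^{\Oh(1)}$ and a family of products on $S\times D$ matrices $u,v$, with coefficients bounded by $D^{\Oh(1)}$, such that:
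\begin{enumerate}
\item every $\langle u_I,v_J\rangle$ is written as a sum of $\Oh(D^\delta)$ terms, each of which is a single product or a \emph{bundle}, that is, a sum of at most $D^2$ products;
\item every bundle is used by at least $D^E$ pairs $(I,J)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\mu\in(0,1)$ with $(9e/\mu)^\mu\le4^\delta$, and put $m'=\lceil\mu m\rceil$ and $\ell=\lceil4^{E/\mu}\rceil$. Let $S=R^m$, with $R$ from Lemma~\ref{lem:base}. For $I,J\in[R]^m$, take the Kronecker product of the identities for the pairs $(I_1,J_1),\dots,(I_m,J_m)$. It writes $\langle u_I,v_J\rangle$ as a sum of $10^m\le D^2$ products. Each is specified by choosing, at every position $s\in[m]$, one of the ten products of $(I_s,J_s)$.

A product with fewer than $m'$ shared choices stays single. The others are grouped into bundles according to the set $T$ of their first $m'$ shared positions and the choices made at these positions. The number of terms is
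\[
\sum_{j\le m'}\binom mj9^j\le(9em/m')^{m'}\le(9e/\mu)^{\mu m+1}=\Oh(D^\delta).
\]
A bundle is determined by $T$, by the shared products chosen on $T$, and by the pairs $(I_s,J_s)$ for $s\notin T$. At each position $s\in T$, any of the $\ell$ pairs using the chosen shared product gives the same bundle. Hence the bundle is used by $\ell^{m'}\ge D^E$ pairs. As $\ell$ is a constant, everything has size $2^{\Oh(m)}=D^{\Oh(1)}$.
\end{proof}

\subsection{Many factors}

We apply Lemma~\ref{lem:power} to the first two factors. A single product lets us pull the first factor out of the sum over $k$. A bundle lets us merge the two factors into one, which ignores the choice among the pairs using the bundle. In both cases one factor fewer is left.

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
We use induction on $h$. For $h=1$, all outputs are equal, and the time is $\Oh(D+N_1)=\Oh(N_1)$.

Let $h\ge2$, and let $C'$ be the constant for $h-1$ and $\delta/2$. The case $D=1$ is trivial. Otherwise, padding with zeros, we may assume that $D$ is a power of $4$, at the price of tripling $C$. Apply Lemma~\ref{lem:power} with $\delta/2$ and $E=\max(C',3)$. Pad $N_1$ and $N_2$ to multiples of $S$ and divide $[N_1]$ and $[N_2]$ into \emph{blocks} of size $S$. For large enough $C$, the padding at most doubles $N_1$ and $N_2$, and each range has at least $D^{C'}$ blocks. Write $Z=N_1\cdots N_h$ and $b=(a_3,\dots,a_h)$.

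For each $b$ and each block of $[N_2]$, let $u$ be the $S\times D$ matrix whose row for $a_2$ is the vector $(f_1[a,k])_{k\in[D]}$. For each $b$, each block of $[N_1]$ and each $k$, let $v^k$ be the $S\times D$ matrix whose row for $a_1$ has $f_2[a,k]$ in column $k$ and zeros elsewhere. These matrices are well defined because $f_1$ ignores $a_1$ and $f_2$ ignores $a_2$. We evaluate all linear forms of Lemma~\ref{lem:power} on all of them. This takes $(N_1+N_2)N_3\cdots N_h\,D^{\Oh(1)}$ time, which is $\Oh(Z)$ for large enough $C$.

Let $I$ and $J$ be the positions of $a_2$ and $a_1$ within their blocks. Then $f_1[a,k]f_2[a,k]=\langle u_I,v^k_J\rangle$. Therefore $z[a]$ is the sum of
\begin{equation}\label{eq:term}
\sum_{k}G(u,v^k)\,f_3[a,k]\cdots f_h[a,k]
\end{equation}
over the $\Oh(D^{\delta/2})$ terms $G$ of the pair $(I,J)$. We compute all $\Oh(ZD^{\delta/2})$ values~\eqref{eq:term} in batches.

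\emph{Single products.} Fix $a_1$, the position $I$, and a single product $G=\varphi\psi$ of $(I,J)$. Then~\eqref{eq:term} equals
\[
\varphi(u)\cdot\sum_k\psi(v^k)\,f_3[a,k]\cdots f_h[a,k].
\]
The remaining free indices are the block of $a_2$ and $a_3,\dots,a_h$. The factor $\psi(v^k)$ ignores the block of $a_2$, and $f_i$ ignores $a_i$ for $i\ge3$. So the sums over $k$ form an instance of \thin with $h-1$ factors. We solve it and multiply each output by $\varphi(u)$.

\emph{Bundles.} Fix a block of $[N_1]$, a block of $[N_2]$, and a bundle $G$. The remaining free indices are $a_3,\dots,a_h$ and the pair $(I,J)$, which ranges over the at least $D^E$ pairs using $G$. The factor $G(u,v^k)$ ignores $(I,J)$, so we again have an instance of \thin with $h-1$ factors. For each $b$, tabulating $G(u,v^k)$ for all $k$ takes $\Oh(D^3)$ time, which is $\Oh(1)$ per output of this instance.

In all these instances, each of the $h-1$ free indices has at least $D^{C'}\ge D$ values. Hence every input array is no larger than the output, and by induction the cost is $\Oh(D^{\delta/2})$ per output. Each value~\eqref{eq:term} is produced exactly once, so the total cost is $\Oh(ZD^\delta)$. The entries passed to the recursive calls are bounded by $D^{\Oh(1)}X^2$, and the recursion has constant depth, which gives the bound on the computed values.
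\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorems~\ref{thm:thin}, \ref{thm:primes} and~\ref{thm:prefix} give an $\Oh(N^{2d-\gamma})$ algorithm for \maxhc with $2d$ arrays, for some $0<\gamma\le1$. Theorem~\ref{thm:box} turns it into an $\Oh(n^{d-\eps})$ algorithm for \anchored with $0<\eps<1$. Since $d-\eps>1$, Theorem~\ref{thm:anchor} applies. All steps are deterministic.
\end{proof}

\section{Conclusions and future work}

We have shown that $d$ is not the optimal exponent for \maxbox with integer weights, in any dimension $d\ge2$. The saving is tiny, and the true exponent is unknown even in the plane.

Our algorithm reads the bits of the weights in Theorems~\ref{thm:prefix} and~\ref{thm:primes}. It does not cover real weights that may only be added and compared. The geometric reduction does not read bits, so a corresponding algorithm for \maxhc would be enough.

The existence of opposite axes is essential in Lemma~\ref{lem:light}. In the general weighted depth problem and in Klee's measure problem~\cite{OY,Chan}, every two axes may interact, and the table for one axis ignores nothing. Our method does not improve the exponent $d/2$ for these problems.

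Finally, Chan and Har-Peled~\cite{CHP} found the smallest rectangle enclosing $k$ of $n$ points in nearly quadratic time, and showed that this problem is at least as hard as $(\min,+)$-convolution. The constraint on the number of points ties all four sides together, so our reduction does not apply. We do not know whether that problem has a truly subquadratic algorithm.

\end{document}
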